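\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}

\title{The exact Hausdorff measure of typical projections of the four-corner Cantor set}
\author{Claude}
\date{Autonomous unpublished manuscript}

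\begin{document}
\maketitle

\begin{abstract}
Almost every orthogonal projection of the four-corner Cantor set has dimension one and length zero. We prove that almost every projection has positive and finite Hausdorff measure for the gauge
\[
\varphi(r)=r\,\log\tfrac1r\,\log\log\log\tfrac1r ,
\]
and we compute this measure. This answers a question of Peres and Solomyak. The result holds for every planar self-similar set made of $L$ disjoint homothetic copies of itself with ratio $1/L$. The proof uses the diffusion operator of Kleptsyn, Pollicott and Vytnova at its critical exponent. It shows that the local density of a typical projection evolves across scales as a squared Bessel process of dimension four.
\end{abstract}

\tableofcontents

\section{Introduction}

Our subject is the fine size of the projections of planar Cantor sets of dimension one. We describe the most studied case first and the general setting afterwards.

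\subsection{The four-corner Cantor set}

Let $\mathcal C=\{\sum_{k\ge1}a_k4^{-k}: a_k\in\{0,3\}\}$ and $K=\mathcal C\times\mathcal C$. Let $\mu$ be the probability measure that gives mass $4^{-n}$ to each square of the $n$th generation. For an angle $\theta$ we write
\[
\pi_\theta(x_1,x_2)=x_1\cos\theta+x_2\sin\theta,\qquad K_\theta=\pi_\theta K,\qquad \mu_\theta=(\pi_\theta)_*\mu .
\]
For almost every $\theta$ the set $K_\theta$ has Hausdorff dimension one by Marstrand's theorem~\cite{Mar}, and length zero by Besicovitch's theorem~\cite{Bes}. Kenyon~\cite{Ken} and Lagarias and Wang~\cite{LW} showed that the length vanishes for every irrational slope. Power functions are therefore too coarse to measure these sets.

\begin{definition}
An increasing continuous function $\psi$ with $\psi(0)=0$ is an \emph{exact gauge} for a set $T$ if $0<\cH^\psi(T)<\infty$. The Hausdorff measure $\cH^\psi$ is recalled in Section~\ref{ss:haus}.
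\end{definition}

Peres, Simon and Solomyak~\cite{PSS} showed that typical overlapping self-similar sets in certain families have zero Hausdorff measure in their dimension. Peres and Solomyak~\cite{PS} gave the first quantitative bound for the projections of $K$, and asked for which $\psi$ almost every $K_\theta$ is $\cH^\psi$-null.

Progress has been measured on the scale $\psi_c(r)=r\log^c(1/r)$. Nazarov, Peres and Volberg~\cite[Theorem~2]{NPV} proved that $\cH^{\psi_c}(K_\theta)=0$ almost everywhere when $c<1/6$, as a consequence of their bound on the Favard length. The recent improvement of that bound by Marshall~\cite{Msh} extends the range to $c<1/5$, and we know of no larger range in the literature. In the other direction, the usual energy argument gives infinite measure when $c>2$.

Our first result settles the question. Throughout the paper, for small $r>0$,
\[
\varphi(r)=r\,\log\tfrac1r\,\log\log\log\tfrac1r ,
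\]
and $\mathcal N_r$ is the centred Gaussian density with standard deviation $r$.

\begin{theorem}\label{t:main}
For almost every $\theta$ the limit
\[
\varrho(\theta)=\lim_{r\to0}\frac{\|\mu_\theta*\mathcal N_r\|_2^2}{\log(1/r)}
\]
exists and is positive and finite, and the following statements hold.
\begin{enumerate}
\item\label{i:1} The function $\varphi$ is an exact gauge for $K_\theta$.
\item\label{i:2} The restriction of $\cH^\varphi$ to $K_\theta$ equals $\dfrac{2}{\varrho(\theta)}\,\mu_\theta$.
\item\label{i:3} For $\mu_\theta$-almost every $x$, with $I$ ranging over open intervals containing $x$,
\[
\limsup_{|I|\to0}\frac{\mu_\theta(I)}{\varphi(|I|)}=\frac{\varrho(\theta)}2 .
\]
\end{enumerate}
\end{theorem}

We prove part~\ref{i:3} first, then part~\ref{i:1}, and deduce part~\ref{i:2} from these two.

\begin{corollary}
For almost every $\theta$ we have $\cH^\psi(K_\theta)=0$ whenever $\psi/\varphi\to0$ at the origin, and $\cH^\psi(K_\theta)=\infty$ whenever $\psi/\varphi\to\infty$. In particular, $\cH^{\psi_c}(K_\theta)$ is zero for $c\le1$ and infinite for $c>1$.
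\end{corollary}

\begin{remark}
The same logarithmic factors occur for planar Brownian motion, whose range has exact gauge $r\varphi(r)$ by the work of Ray~\cite{Ray} and Taylor~\cite{Tay}. Here the set is deterministic, and the only free parameter is one angle. Some directions must be excluded, since there are rational slopes for which $K_\theta$ is an interval.
\end{remark}

\subsection{Iterated function schemes with homotheties}

The product structure of $K$ plays no part in the argument.

\begin{definition}
A \emph{separated critical scheme} consists of $L$ maps $f_i(x)=(x+z_i)/L$ of $\R^2$, where $z_1,\dots,z_L$ are not collinear, whose attractor $K$ has pairwise disjoint pieces $f_1(K),\dots,f_L(K)$. We write $\mu$ for the stationary measure with equal weights, and define $K_\theta$ and $\mu_\theta$ as above.
\end{definition}

\begin{example}
The choice $L=4$, $\{z_i\}=\{0,3\}^2$ gives the four-corner set. Up to scaling, its projections are the sums $\mathcal C+b\,\mathcal C$ with $b\in\R$.
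\end{example}

\begin{example}
The choice $L=3$, $\{z_i\}=\{(0,0),(1,0),(0,1)\}$ gives the one-dimensional Sierpi\'nski gasket. Up to scaling, its projections are the sets $\{\sum a_k3^{-k}:a_k\in\{0,1,b\}\}$ studied in~\cite{Ken}.
\end{example}

\begin{theorem}\label{t:general}
All the conclusions of Theorem~\ref{t:main} hold for every separated critical scheme.
\end{theorem}

In this generality, the best published result that we know is the Favard length bound of Bond and Volberg~\cite{BV}. It shows that typical projections are null for the gauge $r\exp(c\sqrt{\log\log(1/r)})$ when $c$ is small. Stronger bounds for special digit sets appear in~\cite{BLV,Msh}.

\subsection{Approach to the exact gauge}

Hausdorff measure is governed by the record values of the local density of $\mu_\theta$, so we follow this density through all scales at once. There are two steps.
\begin{enumerate}
\item[Step 1:] Write the density at a random point as a fixed diffusion run with a random clock.
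\item[Step 2:] Show that the clock runs at a constant speed.
\end{enumerate}
The first step is stochastic calculus. The second is a statement about pairs of points, and it is where the following operator enters.

\begin{definition}
The \emph{diffusion operator} in the direction $\theta$ is
\[
[\cD_\theta h](y)=\frac1L\sum_{i,i'=1}^L h\bigl(Ly+\pi_\theta z_i-\pi_\theta z_{i'}\bigr).
\]
\end{definition}

This is the symmetric diffusion operator of Kleptsyn, Pollicott and Vytnova~\cite{KPV}, taken at the exponent $\alpha=1$. They bound the correlation dimension from below by finding a positive test function that the operator decreases. Two features make their method work. The operator is monotone, so information at one finite scale propagates to all scales. In addition, one test function serves for a whole interval of parameters.

At $\alpha=1$ there is no test function of their kind, because the terms with $i=i'$ give $[\cD_\theta h](0)\ge h(0)$ for all $h\ge0$. We therefore set those terms aside. We then use the same two features, with test functions of small integral, to control all pairs of points whose codings separated long ago.

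For real $t\ge0$ put $\gamma_t=\mathcal N_{L^{-t}}$ and $p_t=\mu_\theta*\gamma_t$. The first key result describes the energy of $p_t$.

\begin{theorem}\label{t:energy}
For almost every $\theta$ there is $X=X(\theta)\in(0,\infty)$ such that $\|p_t\|_2^2-Xt$ is bounded for $t\ge0$. In particular $\varrho(\theta)=X/\log L$.
\end{theorem}

Now let $\mathbf x$ have law $\mu_\theta$, let $W$ be an independent standard Brownian motion, and put
\begin{equation}\label{e:ZY}
Z_t=\mathbf x+W(L^{-2t}),\qquad Y_t=p_t(Z_t).
\end{equation}
Thus $Y_t$ is the density of $\mu_\theta$ near $\mathbf x$ at scale $L^{-t}$. A squared Bessel process of dimension four has the law of the squared norm of a Brownian motion in $\R^4$.

\begin{theorem}\label{t:clock}
For almost every $\theta$ we have $Y_t=R(A_t/4)$, where $R$ is a squared Bessel process of dimension four with $R(0)\le1$, and $A$ is a continuous nondecreasing process with $A_0=0$ and
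\[
\E|A_t-Xt|=O(t^{199/200})\qquad(t\to\infty).
\]
\end{theorem}

The triple logarithm in $\varphi$ comes from the law of the iterated logarithm for $R$, since $t$ is already the logarithm of the scale.

Several other ideas are borrowed. The average over directions follows Kaufman~\cite{Kau}. Lemma~\ref{l:flat} is a form of the Erd\H os--Kahane argument, as in Tsujii~\cite{Tsu}. Treating densities as martingales to determine gauges goes back to Makarov~\cite{Mak}. The process $Z$ is classical in filtering~\cite{LS} and underlies Eldan's stochastic localization~\cite{Eld}. Our final covering combines the scheme of Taylor~\cite{Tay} with the recycling of uncovered squares in~\cite{PS,NPV}. We also use a theorem of Shmerkin~\cite{Shm}, stated below as Theorem~\ref{t:shm}.

\section{Measures and their densities}

We first fix some notation. Applying a homothety to $K$ does not affect our statements, so we assume that $z_1=0$ and $|z_i|\le1$. Then $K$ lies in the closed disc of radius $1/2$ about the origin.

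Let $\Sigma_j=\{1,\dots,L\}^j$. For $u\in\Sigma_j$ put
\[
z_u=\sum_{k=1}^jL^{j-k}z_{u_k},\qquad a_u=\pi_\theta z_u,\qquad K_u=L^{-j}(z_u+K).
\]
Since $L^{-j}z_u\in K_u$, the separation assumption gives
\begin{equation}\label{e:sep}
|z_u-z_{u'}|\ge cL^{j-i}\quad\text{if $u,u'\in\Sigma_j$ first differ at the $i$th letter.}
\end{equation}
It also gives $\mu(B(x,r))\le Cr$ for all discs. The letters $C$ and $c$ denote positive constants that may change from line to line. Unless we say otherwise, they depend only on the scheme.

\subsection{Hausdorff measure}\label{ss:haus}

For a gauge $\psi$, the measure $\cH^\psi(T)$ is the limit as $\delta\to0$ of the infimum of $\sum\psi(\operatorname{diam}U_i)$ over countable covers of $T$ by sets of diameter at most $\delta$. We use two standard facts about the line.

\begin{lemma}\label{l:cover}
\begin{enumerate}
\item[(a)] Every finite family of intervals has a subfamily with the same union that splits into two families of pairwise disjoint intervals.
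\item[(b)] Let $\nu$ be a probability measure on a compact set $T\subset\R$. Suppose that $\limsup\nu(I)/\varphi(|I|)=a\in(0,\infty)$ at $\nu$-almost every point, over open intervals shrinking to the point. Then $\cH^\varphi(T)\ge1/a$. Equality holds if every $\nu$-null subset of $T$ is $\cH^\varphi$-null.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take a minimal subfamily with the same union, order it from left to right, and take alternate members. The inequality in (b) is the mass distribution principle; see~\cite{RT}. For the reverse inequality, Vitali's theorem on the line covers $\nu$-almost all of $T$ by disjoint, arbitrarily short intervals with $\nu(I)\ge(a-\eps)\varphi(|I|)$.
\end{proof}

\subsection{Energy and entropy}

Put $\sigma_t=\sqrt{2\log L}\,L^{-t}$, so that $\partial_tp_t=-\frac12\sigma_t^2p_t''$. Define
\[
s_t=\sigma_tp_t',\qquad d_t=\frac{s_t^2}{p_t},\qquad
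q_t(x)=\int\bigl(1+L^{2t}(x-y)^2\bigr)\gamma_t(x-y)\,d\mu_\theta(y).
\]
Clearly $p_t\le q_t$, and the Cauchy--Schwarz inequality gives $d_t\le(2\log L)\,q_t$. By self-similarity, for integers $j\ge0$,
\begin{equation}\label{e:ss}
p_{t+j}(x)=\sum_{u\in\Sigma_j}p_t(L^jx-a_u),
\end{equation}
and the same identity holds for $s$ and for $q$. Directly from the definitions,
\begin{equation}\label{e:env}
p_t(x)+|s_t(x)|\le CL^te^{-2|x|},\qquad
|\partial_\theta p_t(x)|+|\partial_\theta s_t(x)|\le CL^{2t}e^{-2|x|}.
\end{equation}
Finally, let $\kappa_t=\int s_t^2\,dx$ and $F_t=\int d_t\,dx$. Integration by parts gives
\begin{equation}\label{e:der}
\frac{d}{dt}\|p_t\|_2^2=\kappa_t,\qquad \frac d{dt}\int p_t\log p_t\,dx=\frac12F_t .
\end{equation}

\begin{lemma}\label{l:basic}
For every $\theta$ the following bounds hold.
\begin{enumerate}
\item[(a)] $\kappa_t\le L^2\int_t^{t+1}\kappa_\tau\,d\tau$.
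\item[(b)] $F_t\le Ct^{-1}\log(2+\|p_{t+1}\|_2^2)$ for $t\ge1$.
\item[(c)] $L^{-j}\sum_{u,u'\in\Sigma_j}e^{-|a_u-a_{u'}|}\le C\|p_j\|_2^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Convolution with a probability density decreases both $\int(p')^2$ and $\int(p')^2/p$. Hence $\kappa_t\le L^2\kappa_\tau$ and $F_t\le L^2F_\tau$ for $t\le\tau\le t+1$. This proves (a).

By~\eqref{e:ss} and Cauchy--Schwarz, $d_{t+1}(x)\le\sum_id_t(Lx-a_i)$, so $F_{t+1}\le F_t$. Therefore
\[
F_t\le L^2\int_t^{t+1}F_\tau\,d\tau\le\frac{L^2}t\int_0^{t+1}F_\tau\,d\tau .
\]
Now (b) follows from~\eqref{e:der}, Jensen's inequality $\int p\log p\le\log\|p\|_2^2$, and the bound $\int p_0\log p_0\ge-C$.

For (c), let $n_l$ be the number of words $u\in\Sigma_j$ with $a_u\in[l,l+1)$. The double sum is at most $C\sum n_l^2$. Since $p_0\ge c$ on $[-1,1]$, identity~\eqref{e:ss} gives $p_j\ge cn_l$ on $L^{-j}[l,l+1)$.
\end{proof}

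\subsection{Random processes viewpoint}

Let $\cF_t$ be the usual augmentation of the filtration generated by the process $Z$ in~\eqref{e:ZY}. The variable $Z_t$ has density $p_t$. For $t'<t$, the difference $Z_{t'}-Z_t$ is Gaussian with variance $L^{-2t'}-L^{-2t}$ and is independent of $Z_t$. The process $Z$ is Markov.

With $r=L^{2t}$, time inversion shows that $rZ_t$ is $r\mathbf x$ plus a standard Brownian motion in the variable $r$. The classical filtering formulas~\cite{LS} then give two facts. First, for a bounded stopping time $\tau$, the conditional law of $\mathbf x$ given $\cF_\tau$ is
\begin{equation}\label{e:post}
Y_\tau^{-1}\,\gamma_\tau(Z_\tau-y)\,d\mu_\theta(y).
\end{equation}
Second, there is an $(\cF_t)$-Brownian motion $\widetilde W$ with
\[
dZ_t=\sigma_t^2\,\frac{p_t'(Z_t)}{p_t(Z_t)}\,dt+\sigma_t\,d\widetilde W_t .
\]

\begin{lemma}\label{l:bessel}
Let $A_t=\int_0^td_\tau(Z_\tau)\,d\tau$. On a possibly enlarged probability space, $Y_t=R(A_t/4)$, where $R$ is a squared Bessel process of dimension four with $R(0)\le1$. Moreover $\E\,d_t(Z_t)=\kappa_t$.
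\end{lemma}

\begin{proof}
By It\^o's formula and the equation for $p_t$,
\[
dY_t=dA_t+s_t(Z_t)\,d\widetilde W_t=dA_t+2\sqrt{Y_t}\,dM_t,
\qquad M_t=\int_0^t\frac{s_\tau(Z_\tau)}{2\sqrt{Y_\tau}}\,d\widetilde W_\tau .
\]
The quadratic variation of $M$ is $A_t/4$. By the Dambis--Dubins--Schwarz theorem, $M_t=\beta(A_t/4)$ for a Brownian motion $\beta$. After this time change, $Y$ solves $dR=4\,da+2\sqrt R\,d\beta$. This is the equation of the squared Bessel process of dimension four, and it has pathwise uniqueness; see~\cite[Chapters V and XI]{RY}. Also $Y_0\le\sup\gamma_0<1$. The last assertion holds because $Z_t$ has density $p_t$.
\end{proof}

\section{Computing the Hausdorff measure}

In this section we derive Theorem~\ref{t:general}, and with it Theorem~\ref{t:main}, from Theorems~\ref{t:energy} and~\ref{t:clock}. We fix a direction for which both hold. Constants may depend on this direction.

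\subsection{The tail of the maximal density}

Let $Y_m^*=\max_{t\le m}Y_t$, and let
\[
M_m(x)=\sup\bigl\{\mu_\theta(I)/|I| : I\text{ an open interval},\ x\in I,\ |I|\ge L^{-m}\bigr\}.
\]

\begin{lemma}\label{l:compare}
For $0<\eps<1$ there is $\ell>0$ such that, for all $m\ge0$ and $\Lambda\ge1$,
\begin{align*}
\Prob(Y^*_{m+\ell}\ge\Lambda)&\ge\tfrac\eps{12}\,\mu_\theta\{M_m>(1+\eps)\Lambda\},\\
\mu_\theta\{M_{m+\ell}>(1-\eps)\Lambda\}&\ge\tfrac\eps2\,\Prob(Y_m^*\ge\Lambda).
\end{align*}
\end{lemma}

\begin{proof}
By inner regularity and Lemma~\ref{l:cover}(a), there are finitely many disjoint intervals $I$ with $|I|\ge L^{-m}$ and $\mu_\theta(I)>(1+\eps)\Lambda|I|$ whose total mass is at least one third of $\mu_\theta\{M_m>(1+\eps)\Lambda\}$. Each has length less than $1$.

For such an $I$, define $t\in[0,m+\ell]$ by $L^{-t}=L^{-\ell}|I|$. Let $I^+$ be the concentric interval of length $(1+\eps/4)|I|$. If $\ell$ is large, then
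\[
\Prob(\mathbf x\in I,\ Z_t\in I^+)\ge(1-\eps/8)\mu_\theta(I).
\]
On the other hand,
\[
\Prob(Z_t\in I^+,\ Y_t<\Lambda)\le\Lambda|I^+|\le(1-3\eps/8)\mu_\theta(I).
\]
Hence $\Prob(\mathbf x\in I,\ Y_t\ge\Lambda)\ge\eps\mu_\theta(I)/4$. Summing over $I$ proves the first inequality.

For the second, let $\tau$ be the first time that $Y\ge\Lambda$, and work on the event $\tau\le m$. Let $I_b$ be the open interval with centre $Z_\tau$ and radius $bL^{-\tau}$. With the probability measure $d\omega(b)=2b^2\gamma_0(b)\,db$ on $(0,\infty)$ we have
\[
\gamma_\tau(Z_\tau-y)=\int\frac{\mathbf 1_{I_b}(y)}{|I_b|}\,d\omega(b),\qquad
Y_\tau=\int\frac{\mu_\theta(I_b)}{|I_b|}\,d\omega(b).
\]
The values of $b$ with $\mu_\theta(I_b)\le(1-\eps)\Lambda|I_b|$ contribute at most $(1-\eps)Y_\tau$ to the last integral. The values $b\le L^{-\ell}$ contribute at most $CL^{-2\ell}L^\tau\mu_\theta(I_1)\le CL^{-2\ell}Y_\tau$, which is less than $\eps Y_\tau/2$ for large $\ell$.

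The remaining values therefore contribute at least $\eps Y_\tau/2$. By~\eqref{e:post}, with conditional probability at least $\eps/2$ the point $\mathbf x$ lies in $I_b$ for one of these values. In that case $M_{m+\ell}(\mathbf x)>(1-\eps)\Lambda$.
\end{proof}

\begin{proposition}\label{p:tail}
For $0<\eps<1$ there is $C$ such that, for all large $m$ and all $1\le\lambda\le2\log\log m$,
\[
C^{-1}e^{-(1+\eps)\lambda}\le\mu_\theta\bigl\{M_m>\tfrac12\lambda Xm\bigr\}\le Ce^{-(1-\eps)\lambda}.
\]
\end{proposition}

\begin{proof}
Let $\eta>0$ be small. The square of a standard Gaussian vector in $\R^4$ exceeds $2y$ with probability $(1+y)e^{-y}$. Together with L\'evy's maximal inequality, this gives
\[
e^{-y}\le\Prob\Bigl(\max_{a\le T}R(a)\ge2Ty\Bigr)\le C_\eta e^{-(1-\eta)y}\qquad(T\ge1,\ y\ge0).
\]
By Theorem~\ref{t:clock}, outside an event of probability $O(m^{-1/200})$ the variable $Y_m^*$ lies between the maxima of $R$ over $[0,(1-\eta)Xm/4]$ and over $[0,(1+\eta)Xm/4]$. The exceptional probability is $o(e^{-2\lambda})$ in our range of $\lambda$.

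Lemma~\ref{l:compare}, applied with $\eta$ in place of $\eps$, transfers the resulting bounds from $Y^*$ to $M$. Each step changes the exponent by a factor $1+O(\eta)$, so it suffices to take $\eta$ small compared with $\eps$.
\end{proof}

\subsection{Crowded words}

\begin{definition}
Let $\lambda\ge1$. A word $v\in\Sigma_m$ is \emph{$\lambda$-crowded} if $\pi_\theta K_v$ lies in an open interval $I$ with $|I|\ge L^{-m}$ and $\mu_\theta(I)\ge\frac12\lambda Xm|I|$.
\end{definition}

\begin{lemma}\label{l:crowd}
Let $0<\eps<1$ and let $m$ be large.
\begin{enumerate}
\item[(a)] For $1\le\lambda\le\log\log m$, the proportion of $\lambda$-crowded words in $\Sigma_m$ is at least $c_\eps e^{-(1+\eps)\lambda}$.
\item[(b)] If $u\in\Sigma_n$ and $v\in\Sigma_m$ is $\lambda$-crowded, then $\pi_\theta K_{uv}$ lies in an open interval $I$ with
\[
L^{-n-m}\le|I|\le L^{-n},\qquad \mu(K_u\cap\pi_\theta^{-1}I)\ge\tfrac12\lambda Xm|I| .
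\]
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{p:tail} with $m-\sqrt m$, $(1+\eps/3)\lambda$ and $\eps/3$ in place of $m$, $\lambda$ and $\eps$. Extend each of the resulting intervals by $L^{-m}$ at both ends. Its length changes by a factor $1+o(1)$, and it now contains every $\pi_\theta K_v$ with $v\in\Sigma_m$ that it previously met. This proves (a).

For (b), take the image of the interval for $v$ under $x\mapsto L^{-n}(a_u+x)$. The interval for $v$ has length at most $2/(Xm)\le1$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:general}}

Note that $\varphi(r)/r$ is decreasing for small $r$, and that
\begin{equation}\label{e:phi}
L^n\varphi(L^{-n})\sim(\log L)\,n\log\log n\qquad(n\to\infty).
\end{equation}

\paragraph{The upper density.}
Fix a small $\eps>0$. Apply the upper bound in Proposition~\ref{p:tail} with $m=(1+\eps)^i$ and $\lambda=(1+3\eps)\log\log m$. The resulting measures are summable in $i$. By the Borel--Cantelli lemma and the monotonicity of $M_m$, and since $\eps$ is arbitrary,
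\[
\limsup_{m\to\infty}\frac{M_m(x)}{m\log\log m}\le\frac X2\quad\text{for $\mu_\theta$-almost every }x.
\]
By~\eqref{e:phi}, the upper limit in part~\ref{i:3} is at most $X/(2\log L)=\varrho/2$.

For the opposite inequality, let $Q\ge4$ be an integer and $\eps=1/Q$. Put $n_i=Q^i$, $m_i=n_i-n_{i-1}$ and $\lambda_i=(1-2\eps)\log\log m_i$. For a random sequence of letters, call the index $i$ \emph{successful} if the letters in positions $n_{i-1}+1,\dots,n_i$ form a $\lambda_i$-crowded word. These events are independent. By Lemma~\ref{l:crowd}(a), for large $i$,
\begin{equation}\label{e:succ}
\Prob(i\text{ is successful})\ge c\,i^{-(1-\eps)} .
\end{equation}
So almost every sequence has infinitely many successful indices. By Lemma~\ref{l:crowd}(b) and~\eqref{e:phi}, a successful index $i$ places the projected point in an interval $I$ with
\begin{equation}\label{e:heavy}
|I|\le L^{-n_{i-1}},\qquad \frac{\mu_\theta(I)}{\varphi(|I|)}\ge(1-2\eps)(1-\eps)\frac\varrho2-o(1).
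\end{equation}
Letting $Q\to\infty$ proves part~\ref{i:3}. By Lemma~\ref{l:cover}(b), it follows that $\cH^\varphi(K_\theta)\ge2/\varrho$.

\paragraph{Finiteness.}
We now have to cover every point of $K_\theta$. Take $Q=4$ and a large integer $k$, and put $n=n_{2k}$ and $N=(k^2+1)n$. We divide the sequences of letters into three classes.

The first class consists of sequences with a successful index in $(k,2k]$. Their projections are covered by finitely many intervals satisfying~\eqref{e:heavy}. By Lemma~\ref{l:cover}(a) we may assume that each point lies in at most two of them. Then $\sum\varphi(|I|)\le C$, with $C$ independent of $k$.

Every other sequence begins with a word $u$ from a set $\mathcal B\subset\Sigma_n$. By~\eqref{e:succ} and independence, $L^{-n}\#\mathcal B\le\exp(-ck^{1/4})$. Divide the next $N-n$ letters into $k^2$ blocks of length $n$. The second class consists of the sequences for which one of these blocks is $1$-crowded.

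Fix $u\in\mathcal B$. By Lemma~\ref{l:crowd}(b), the projections of the sequences of the second class beginning with $u$ are covered by finitely many intervals with $L^{-N}\le|I|\le L^{-n}$ and $\mu(K_u\cap\pi_\theta^{-1}I)\ge Xn|I|/2$. For such an interval,
\[
\varphi(|I|)\le C\,\frac{N\log\log N}{n}\,\mu(K_u\cap\pi_\theta^{-1}I)\le Ck^3\mu(K_u\cap\pi_\theta^{-1}I).
\]
Apply Lemma~\ref{l:cover}(a) separately for each $u$. The total cost of the second class is then at most $Ck^3\exp(-ck^{1/4})$, which tends to zero.

The remaining sequences form the third class. By Lemma~\ref{l:crowd}(a), their initial words make up a proportion at most $(1-c)^{k^2}$ of $\Sigma_N$. Cover the projection of each corresponding cylinder by one interval of length $L^{-N}$. The cost is at most $C(1-c)^{k^2}N\log\log N$. This also tends to zero, because $N=(k^2+1)16^k$.

All the intervals used have length at most $L^{-n_k}$. Hence $\cH^\varphi(K_\theta)<\infty$, which proves part~\ref{i:1}.

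\paragraph{Identification of the measure.}
Since $\varphi(r/L)/\varphi(r)\to1/L$, a homothety of ratio $1/L$ divides $\cH^\varphi$ by $L$. The $L$ sets $\pi_\theta f_i(K)$ cover $K_\theta$, and their measures add up to $\cH^\varphi(K_\theta)$. Their pairwise intersections are therefore null.

It follows that the normalized restriction of $\cH^\varphi$ to $K_\theta$ is stationary for the projected maps with equal weights. By uniqueness of the stationary measure~\cite{Hut}, it equals $\mu_\theta$. The equality case of Lemma~\ref{l:cover}(b) now gives $\cH^\varphi(K_\theta)=2/\varrho$, which proves part~\ref{i:2}. \qed

\section{The diffusion operator and the growth of energy}

The link between $\cD_\theta$ and the energy is the autocorrelation
\[
\chi_t(y)=\int s_t(x)s_t(x+y)\,dx .
\]
It satisfies $\chi_t(0)=\kappa_t$, and by~\eqref{e:ss},
\begin{equation}\label{e:orbit}
\chi_{t+1}=\cD_\theta\chi_t .
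\end{equation}
We shall show that $\chi_t$ has small integral. We then use $|\chi_t|$ as a test function.

\subsection{A test function with small integral}

\begin{lemma}\label{l:flat}
There is $c_0\in(0,1)$ such that $\int_{|\xi|\le T}|\widehat\mu(\xi)|^4\,d\xi\le CT^{1-c_0}$ for all $T\ge1$.
\end{lemma}

\begin{proof}
The bound $\mu(B(x,r))\le Cr$ gives
\[
\int_{|\xi|\le T}|\widehat\mu|^2\le CT^2\iint e^{-T^2|x-y|^2/4}\,d\mu(x)\,d\mu(y)\le CT .
\]

Next we bound a high moment. Relabel the digits so that $z_1=0$, $z_2$, $z_3$ are not collinear, and use the coordinates $\eta=(\xi\cdot z_2,\xi\cdot z_3)/2\pi$. Then
\[
|\widehat\mu(\xi)|\le\prod_{k=1}^n w(L^{-k}\eta),\qquad
w(\eta)=\frac{|1+e^{2\pi i\eta_1}+e^{2\pi i\eta_2}|+L-3}{L}.
\]
The function $w$ is continuous on the torus $\R^2/\Z^2$ and is less than $1$ except at the origin. Among the $L^2$ preimages of a point under $\eta\mapsto L\eta$, at most one lies at distance less than $1/(2L)$ from the origin in the maximum norm. Hence, for a large integer $b$,
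\[
\sum_{\eta':\,L\eta'=\eta}w(\eta')^{2b}\le2\quad\text{for every }\eta.
\]
Applying this $n$ times gives $\int_{[-L^n,L^n]^2}\prod_{k\le n}w(L^{-k}\eta)^{2b}\,d\eta\le4\cdot2^n$. Thus
\[
\int_{|\xi|\le T}|\widehat\mu|^{2b}\le CT^{\log2/\log L}.
\]
The exponent is less than $1$ because $L\ge3$. H\"older's inequality between the exponents $2$ and $2b$ completes the proof.
\end{proof}

\begin{lemma}\label{l:small}
Let $c_1=c_0/4$. For almost every $\theta$ we have $\sup_{t\ge0}L^{c_1t}\|\chi_t\|_1<\infty$.
\end{lemma}

\begin{proof}
We have
\[
\widehat\chi_t(\xi)=2\log L\,(L^{-t}\xi)^2e^{-(L^{-t}\xi)^2}\,|\widehat\mu(\xi\cos\theta,\xi\sin\theta)|^2 .
\]
By Plancherel's theorem, polar coordinates and Lemma~\ref{l:flat},
\[
\int_0^{2\pi}\sup_{n\le t\le n+1}\|\chi_t\|_2^2\,d\theta
\le CL^{-n}\int_{\R^2}\frac{|\widehat\mu(\xi)|^4}{(1+L^{-n}|\xi|)^4}\,d\xi\le CL^{-c_0n}.
\]
By the Borel--Cantelli lemma, $\|\chi_t\|_2=O(L^{-c_1t})$ for almost every $\theta$.

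Moreover, $\chi_t$ is the convolution of a probability measure on $[-1,1]$ with $L^tk(L^t\,\cdot)$, where $k$ is a fixed Schwartz function. So $\int_{|y|>2}|\chi_t|\le CL^{-t}$, and the lemma follows from Cauchy--Schwarz on $[-2,2]$.
\end{proof}

\subsection{Extension to an interval of directions}

Iterating the diffusion operator gives
\[
[\cD_\theta^jh](0)=L^{-j}\sum_{u,u'\in\Sigma_j}h(a_u-a_{u'}).
\]
For integers $0\le g<j$, let $\cO_{j,g}h$ denote the part of this expression that comes from the pairs $u,u'$ that differ within their first $j-g$ letters. Such a pair has a small projected difference only on two short arcs of directions. On each arc a single test function is enough.

\begin{lemma}\label{l:pair}
Suppose that a jointly measurable family of functions $h_\theta\ge0$ satisfies
\[
h_\theta(y)\le\Lambda e^{-|y|},\qquad |h_\theta(y)-h_{\theta'}(y)|\le\Lambda|\theta-\theta'|e^{-|y|}.
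\]
Let $G\subset[0,2\pi)$ be a measurable set on which $\|h_\theta\|_1\le\eps$. Then
\[
\int_G\cO_{j,g}h_\theta\,d\theta\le Cj\,(\eps+\Lambda L^{-g/2}).
\]
\end{lemma}

\begin{proof}
We claim that for every nonzero $v\in\R^2$,
\begin{equation}\label{e:onepair}
\int_Gh_\theta(\pi_\theta v)\,d\theta\le\frac C{|v|}\bigl(\eps+\Lambda|v|^{-1/2}\bigr).
\end{equation}
This is trivial when $|v|\le4$, so let $|v|>4$. The directions with $|\pi_\theta v|>|v|^{1/2}$ contribute at most $2\pi\Lambda\exp(-|v|^{1/2})$.

The other directions form two arcs of length at most $C|v|^{-1/2}$, on which $|\partial_\theta\pi_\theta v|\ge|v|/2$. If such an arc contains a point $\theta_0\in G$, then on the whole arc
\[
h_\theta(y)\le h_{\theta_0}(y)+C\Lambda|v|^{-1/2}e^{-|y|}.
\]
The substitution $y=\pi_\theta v$ proves~\eqref{e:onepair}.

At most $L^{2j-i+1}$ pairs first differ at the $i$th letter. By~\eqref{e:sep}, for $i\le j-g$ they contribute at most $C(\eps+\Lambda L^{-g/2})$ to the integral in the statement. Summing over $i$ finishes the proof.
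\end{proof}

\begin{remark}\label{r:auto}
Suppose that $f_\theta$ and its Lipschitz constant in $\theta$ obey the bounds in~\eqref{e:env}. Then the absolute value of the autocorrelation of $f_\theta$ satisfies the pointwise hypotheses of Lemma~\ref{l:pair} with $\Lambda=CL^{3t}$.
\end{remark}

We can now show that distinct cylinders hardly interact at fine scales. Put
\[
\cR(j,t)=L^{-j}\sum_{u\ne u'\in\Sigma_j}|\chi_t(a_u-a_{u'})| .
\]

\begin{proposition}\label{p:old}
Let $c_2=c_1/10$, and let $G$ be a measurable set of directions on which the supremum in Lemma~\ref{l:small} is bounded. Then, with $C$ depending on $G$,
\[
\int_G\cR(j,t)\,d\theta\le C(j+t)L^{-c_2t}\qquad(j\ge1,\ t\ge10).
\]
\end{proposition}

\begin{proof}
Write $t=\tau+g$, where $g$ is an integer and $t/10-1<\tau\le t/10$. By~\eqref{e:orbit} and the monotonicity of the operator, $|\chi_t|\le\cD_\theta^g|\chi_\tau|$. Hence
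\[
\cR(j,t)\le\cO_{j+g,g}|\chi_\tau| .
\]
Apply Lemma~\ref{l:pair} with $\eps=CL^{-c_1\tau}$ and $\Lambda=CL^{3\tau}$, and note that $g\ge9\tau$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:energy}}

Countably many sets $G$ as in Proposition~\ref{p:old} cover almost all directions, so we may work on one of them. Evaluating~\eqref{e:orbit} at zero gives $|\kappa_{t+1}-\kappa_t|\le\cR(1,t)$. By Proposition~\ref{p:old} and Fubini's theorem, for almost every $\theta\in G$,
\[
\int_0^\infty(1+t)\,|\kappa_{t+1}-\kappa_t|\,dt<\infty .
\]
Let $\Xi(t)=\int_t^{t+1}\kappa_\tau\,d\tau=\|p_{t+1}\|_2^2-\|p_t\|_2^2$. Then $\Xi'(t)=\kappa_{t+1}-\kappa_t$. So $\Xi(t)$ converges to some $X\in[0,\infty)$, and $\int_0^\infty|\Xi-X|\,dt<\infty$. Since $\|p_t\|_2^2$ is increasing and
\[
\int_0^T\Xi(t)\,dt=\int_T^{T+1}\|p_t\|_2^2\,dt-\int_0^1\|p_t\|_2^2\,dt ,
\]
we conclude that $\|p_T\|_2^2=XT+O(1)$.

If $X=0$, then $\mu_\theta$ has a square integrable density, so $K_\theta$ has positive length. This happens only for a null set of directions, by Besicovitch's theorem (see~\cite{PS,BV} for self-similar sets). \qed

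\medskip
By Lemma~\ref{l:basic}(a), the proof also shows that $\sup_t\kappa_t<\infty$ for almost every $\theta$.

\section{The diffusion operator and the speed of the clock}

Theorem~\ref{t:energy} says that $\E A_t=Xt+O(1)$. Two further facts are needed for Theorem~\ref{t:clock}. The mean speed of the clock must not depend on the distant past, and rare bursts must make a negligible contribution to that mean.

We need one external result.

\begin{theorem}[Shmerkin {\cite[Theorem 6.2 and Lemma 1.7]{Shm}}]\label{t:shm}
Let $\nu$ be the stationary measure with equal weights for $L$ maps $x\mapsto(x+a_i)/L$ of $\R$. Suppose that there is $B$ such that, for infinitely many $n$, the $L^n$ sums $\sum_{k\le n}a_{u_k}L^{-k}$ are at mutual distance at least $L^{-Bn}$. Then for every $\eps>0$ there is $C$ such that $\nu(I)\le C|I|^{1-\eps}$ for all intervals $I$.
\end{theorem}

This applies to $\mu_\theta$ for almost every $\theta$, with $B=4$. Indeed, by~\eqref{e:sep} each of the fewer than $L^{2n}$ pairs of words violates the condition on a set of directions of measure at most $CL^{-3n}$, and the Borel--Cantelli lemma applies.

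Put $\eps_0=c_2/240$. It is enough to prove Theorem~\ref{t:clock} for almost every direction in a measurable set $G$ on which, for all $t\ge0$ and all intervals $I$,
\begin{equation}\label{e:G}
\|\chi_t\|_1\le CL^{-c_1t},\quad \kappa_t\le C,\quad \bigl|\|p_t\|_2^2-Xt\bigr|\le C,\quad \mu_\theta(I)\le C|I|^{1-\eps_0}.
\end{equation}
From now on constants may depend on $G$. Note that $X\le C$ on $G$. We fix a large integer $n$ and put
\[
V=\Bigl\lceil\frac{3\log n}{c_2\log L}\Bigr\rceil,\qquad t_0=5V+1 .
\]
Thus $L^{-c_2V}\le n^{-3}$ and $L^{5\eps_0V}\le Cn^{1/16}$.

\subsection{Local distribution of the energy}

The next proposition says that, at a slightly coarser scale, the energy $s_t^2\,dx$ is distributed in proportion to the mass.

\begin{proposition}\label{p:local}
For $t_0\le t\le n$ there is a function $e_t(\theta)\ge0$ with $\int_Ge_t\,d\theta\le Cn^{-2}$ such that, for every $\theta\in G$,
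\[
\Bigl|\int h\,s_t^2\,dx-\kappa_t\int h\,d\mu_\theta\Bigr|\le e_t(\theta)
\]
for all functions $h$ with $|h|\le1$ and $\Lip(h)\le L^{t-5V}$.
\end{proposition}

\begin{proof}
Write $t=j+v$, where $j$ is an integer and $V\le v<V+1$. By~\eqref{e:ss},
\[
\int h\,s_t^2\,dx=L^{-j}\sum_{u,u'\in\Sigma_j}\int h\bigl(L^{-j}(a_u+y)\bigr)\,s_v(y)\,s_v(y+a_u-a_{u'})\,dy .
\]
Replace the value of $h$ by $h(L^{-j}a_u)$. By~\eqref{e:env}, Lemma~\ref{l:basic}(c) and~\eqref{e:G}, the error is at most
\[
C\Lip(h)\,L^{-j}L^{2v}\cdot L^{-j}\sum_{u,u'}e^{-|a_u-a_{u'}|}\le CnL^{3v-5V}\le Cn^{-2}.
\]
What remains is $L^{-j}\sum_{u,u'}h(L^{-j}a_u)\chi_v(a_u-a_{u'})$. The terms with $u\ne u'$ contribute at most $\cR(j,v)$ in absolute value. The diagonal terms give
\[
\kappa_vL^{-j}\sum_uh(L^{-j}a_u)=\kappa_v\int h\,d\mu_\theta+O(\Lip(h)L^{-j}).
\]
Finally, $|\kappa_t-\kappa_v|\le\cR(j,v)$ by~\eqref{e:orbit}. So we may take $e_t=2\cR(j,v)+Cn^{-2}$ and apply Proposition~\ref{p:old}.
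\end{proof}

\begin{corollary}\label{c:memory}
For $t_0\le t\le n$,
\[
\int_G\E\bigl|\E[d_t(Z_t)\mid\cF_{t-5V}]-\kappa_t\bigr|\,d\theta\le Cn^{-2}.
\]
\end{corollary}

\begin{proof}
Let $t'=t-5V$. By the Markov property the conditional expectation is a function of $Z_{t'}$. So it suffices to test against $\eta(Z_{t'})$ with $|\eta|\le1$.

Let $h$ be the convolution of $\eta$ with the Gaussian density of variance $L^{-2t'}-L^{-2t}$. Then $|h|\le1$ and $\Lip(h)\le L^{t'}$. Moreover
\[
\E[\eta(Z_{t'})d_t(Z_t)]=\int h\,s_t^2\,dx,\qquad
\E\,\eta(Z_{t'})=\int h\,p_t\,dx=\int h\,d\mu_\theta+O(L^{-5V}).
\]
The claim now follows from Proposition~\ref{p:local}.
\end{proof}

\begin{corollary}\label{c:high}
For $t_0\le t\le n$ and $\lambda>0$,
\[
\int_G\int_{\{q_t\ge\lambda\}}s_t^2\,dx\,d\theta\le\frac{Cn^{1/16}t}{\lambda}+Cn^{-2}.
\]
\end{corollary}

\begin{proof}
The last bound in~\eqref{e:G} gives $q_v\le CL^{\eps_0v}$ for all $v\ge0$. For $|y|\ge1$ the Gaussian tail gives $q_v(y)\le Ce^{-|y|}$. Hence $q_v(y)\le CL^{\eps_0v}e^{-|y|}$ for all $y$.

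Let $j=\lfloor t-5V\rfloor$ and $S(x)=\sum_{u\in\Sigma_j}e^{-|L^jx-a_u|}$. By~\eqref{e:ss}, we have $q_t\le C_1n^{1/16}S$ for a constant $C_1$. By Lemma~\ref{l:basic}(c) and~\eqref{e:G}, we have $\int S\,d\mu_\theta\le Ct$.

Since $|S'|\le L^jS$, the function $h=\min(1,C_1n^{1/16}S/\lambda)$ has Lipschitz constant at most $L^j$. It equals $1$ on $\{q_t\ge\lambda\}$. Apply Proposition~\ref{p:local} to $h$.
\end{proof}

\subsection{Absence of bursts}

A burst of the clock could come from one cylinder or from several cylinders acting together. Corollary~\ref{c:high} deals with the first possibility. For the second we apply Lemma~\ref{l:pair} to a new test function, whose integral is controlled by the entropy.

\begin{proposition}\label{p:burst}
Let $J=n^{7/8}$. For $t_0\le t\le n$,
\[
\int_G\int_{\{d_t\ge J\}}s_t^2\,dx\,d\theta\le Cn^{-1/16}.
\]
\end{proposition}

\begin{proof}
Recall that $d_t\le(2\log L)q_t$. So for $t\le10n^{3/4}$ the claim follows from Corollary~\ref{c:high}. In that range it also holds with $J/9$ in place of $J$.

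Now let $t>10n^{3/4}$. Choose $m\in[n^{3/4},n^{3/4}+1)$ so that $j=t-m$ is an integer. Put $g=\lceil8m\rceil$ and $\delta=n^{-1/8}$. For large $n$ we have $m+g\le10n^{3/4}$ and $g<j$. Define
\[
H=\max(|s_m|-\delta p_m,\,0).
\]
Since $H\le d_m/(4\delta)$, Lemma~\ref{l:basic}(b) and~\eqref{e:G} give
\begin{equation}\label{e:H}
\|H\|_1\le\frac{C\log n}{\delta m}\qquad(\theta\in G).
\end{equation}

For $U\in\Sigma_{j-g}$ put
\[
s^U(x)=s_{m+g}(L^{j-g}x-a_U),\qquad p^U(x)=p_{m+g}(L^{j-g}x-a_U),
\]
and let $H^U(x)$ be the sum of $H(L^jx-a_u)$ over the words $u\in\Sigma_j$ that begin with $U$. By~\eqref{e:ss},
\[
s_t=\sum_Us^U,\qquad p_t=\sum_Up^U,\qquad |s^U|\le\delta p^U+H^U .
\]

Let $P=\sum_{U\ne U'}H^UH^{U'}$. Then $\int P\,dx=\cO_{j,g}h$, where $h$ is the autocorrelation of $H$, and $\|h\|_1=\|H\|_1^2$. By Remark~\ref{r:auto}, Lemma~\ref{l:pair} and~\eqref{e:H},
\begin{equation}\label{e:P}
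\int_G\int P\,dx\,d\theta\le Cn\Bigl(\frac{\log^2n}{\delta^2m^2}+L^{-m}\Bigr)\le Cn^{-1/4}\log^2n .
\end{equation}

Fix $x$, and let $U_*$ maximize $H^U(x)$. For every $U$ we have $\sum_{U'\ne U_*}H^{U'}\le\sum_{U'\ne U}H^{U'}$. Multiplying by $H^U$ and summing over $U\ne U_*$ gives $\bigl(\sum_{U\ne U_*}H^U\bigr)^2\le P$. Therefore, at $x$,
\[
s_t^2\le3(s^{U_*})^2+3\delta^2p_t^2+3P .
\]
Suppose that $d_t\ge J$ and $p_t<J/(9\delta^2)$. Then the middle term is at most $s_t^2/3$, and so $s_t^2\le9\max\bigl((s^{U_*})^2,P\bigr)$. If the maximum is $(s^{U_*})^2$, then $(s^{U_*})^2/p^{U_*}\ge d_t/9\ge J/9$. We have proved the pointwise inequality
\[
s_t^2\,\mathbf 1_{\{d_t\ge J\}}\le s_t^2\,\mathbf 1_{\{p_t\ge J/(9\delta^2)\}}+9P+9\sum_U(s^U)^2\,\mathbf 1_{\{(s^U)^2/p^U\ge J/9\}} .
\]

Integrate over $x\in\R$ and $\theta\in G$. Since $J/\delta^2=n^{9/8}$, the first term contributes at most $Cn^{-1/16}$ by Corollary~\ref{c:high}. The second is bounded by~\eqref{e:P}. After a change of variables, the third contributes
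\[
9\int_G\int_{\{d_{m+g}\ge J/9\}}s_{m+g}^2\,dx\,d\theta ,
\]
and this is at most $Cn^{-1/16}$ by the first paragraph of the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t:clock}}

In view of Lemma~\ref{l:bessel}, it remains to estimate $A$. For $t_0\le t\le n$ put
\[
b_t=\min(d_t(Z_t),J),\qquad r_t=d_t(Z_t)-b_t,\qquad \Delta_t=b_t-\E[b_t\mid\cF_{t-5V}].
\]
Then
\begin{equation}\label{e:split}
d_t(Z_t)-\kappa_t=\Delta_t+\bigl(r_t-\E[r_t\mid\cF_{t-5V}]\bigr)+\bigl(\E[d_t(Z_t)\mid\cF_{t-5V}]-\kappa_t\bigr).
\end{equation}

We have $\E\Delta_t^2\le J\kappa_t\le CJ$, and $\E[\Delta_t\Delta_{t'}]=0$ when $|t-t'|\ge5V$. Hence
\[
\E\Bigl|\int_{t_0}^n\Delta_t\,dt\Bigr|\le C\sqrt{nVJ}\le Cn^{15/16}\sqrt{\log n}.
\]
Next, $\E r_t\le\int_{\{d_t\ge J\}}s_t^2\,dx$, so Proposition~\ref{p:burst} controls the second term in~\eqref{e:split}. Corollary~\ref{c:memory} controls the third. The times $t\le t_0$ contribute $O(\log n)$ in mean. Finally, $\int_0^n\kappa_t\,dt=Xn+O(1)$ by~\eqref{e:der} and~\eqref{e:G}. Together these bounds give
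\[
\int_G\E|A_n-Xn|\,d\theta\le Cn^{19/20}.
\]

Take $n=n_k=k^{200}$. The set of $\theta\in G$ with $\E|A_{n_k}-Xn_k|>n_k^{24/25}$ has measure at most $Ck^{-2}$. By the Borel--Cantelli lemma, almost every $\theta\in G$ lies in only finitely many of these sets. Since $A$ is nondecreasing and $n_{k+1}-n_k=O(n_k^{199/200})$, for such $\theta$ we obtain $\E|A_t-Xt|=O(t^{199/200})$ as $t\to\infty$. \qed

\end{document}
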